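\documentclass[12pt,fleqn]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\i{\mathrm{i}}
\def\e{\mathrm{e}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fm{\mathfrak{m}}
\def\fz{\mathfrak{z}}
\def\rel{\mathrm{rel}}
\def\inn{\mathrm{int}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\vt{\vartheta}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\title{Newton's law for the threshold bound states\\ of the BFSS matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two zero energy bound states of the BFSS matrix model, of
arbitrary ranks $N_1$ and $N_2$, scatter at fixed relative velocity $v$ and
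large impact parameter $b$ with the phase
$N_1N_2|v|^3|b|^{-6}+o(|b|^{-6})$, whatever their polarizations. This is the
phase due to the potential $-\frac{15}{16}N_1N_2|v|^4r^{-7}$ between gravitons
in eleven-dimensional supergravity.
\end{abstract}

\section{Introduction}

The matrix model of \cite{dhn,bfss} has the Hamiltonian
\[
H=\frac12|P|^2+\frac14\sum_{i,j}|[X_i,X_j]|^2
+\frac{\i}{2}\gamma^i_{\alpha\beta}\langle X_i,[\theta_\alpha,\theta_\beta]\rangle\ .
\]
Here $X_1,\ldots,X_9$ lie in $\fg=\mathfrak{su}(N)$, with
$\langle A,B\rangle=-\mathrm{tr}\,AB$, and $P=-\i\nabla$. The $\gamma^i$ are real
symmetric $16\times16$ Dirac matrices. The components of the fermions in an
orthonormal basis of $\fg$ obey
$\{\theta_{\alpha A},\theta_{\beta B}\}=\delta_{\alpha\beta}\delta_{AB}$ and act
irreducibly on a space $\mathcal F$. On the $SU(N)$ invariant vectors of
$\mathrm L^2(\fg^9)\otimes\mathcal F$, which form the Hilbert space, the
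supercharges
\[
Q_\alpha=\langle(\gamma^i\theta)_\alpha,P_i\rangle
+\frac12\langle(\gamma^{ij}\theta)_\alpha,[X_i,X_j]\rangle
\]
satisfy $\{Q_\alpha,Q_\beta\}=2\delta_{\alpha\beta}H$. Both $Q_\alpha$ and $H$ are
essentially self-adjoint on the invariant $C_0^\infty$ vectors \cite{ch}.

The spectrum of $H$ is $[0,\infty)$ \cite{dln}. In the simplified model with
potential $x^2y^2$, zero is not an eigenvalue \cite{ghh}. For $H$ it is: by
\cite[Theorem 1.1]{oa}, for every $N\ge2$ the kernel of $H$ is one-dimensional
and $Spin(9)$ invariant. Let $\Omega_N$ be a unit vector spanning it, and let
$\Omega_1=1$. These states matter because $\Omega_N$ is supposed to be a graviton
of eleven dimensions carrying $N$ units of light-like momentum \cite{bfss}. If
that is so, two of them at distance $r$ and relative velocity $v$ must attract
each other through the potential
\begin{equation}
V=-\frac{15}{16}\,N_1N_2\,\frac{|v|^4}{r^7}\ ,
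\label{newton}
\end{equation}
which is Newton's law for these particles \cite{bfss,bbpt}. We show that they do.

To state this, let $N=N_1+N_2$ and
\[
T=\frac{\i}{N}\,\mathrm{diag}(N_2 1_{N_1},-N_1 1_{N_2})\ ,\qquad
\mu=|T|^2=\frac{N_1N_2}{N}\ .
\]
Two distant blocks are described by $X=xT+Y+W$. Here $x\in\R^9$ is their relative
position, $Y$ has entries in $\mathfrak{su}(N_1)\oplus\mathfrak{su}(N_2)$, and $W$ is
off-diagonal, in the gauge $x\cdot W=0$. The off-diagonal variables form a
supersymmetric oscillator of frequency $r=|x|$ with a unique ground state $\Phi$.
The relative motion has the Hamiltonian $H^\rel=p^2/2\mu$ on
$\mathrm L^2(\R^9)\otimes\C^{256}$, where $\C^{256}$ carries the $16$ fermions
$\vt_\alpha$ along $T$. We put $v=p/\mu$ and
$\Omega=\Omega_{N_1}\otimes\Omega_{N_2}$. Let $J_0(\varphi\otimes\Omega)$ be the gauge
invariant extension of $\varphi(x)\Omega(Y)\Phi$, cut off to the region where the
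blocks are well separated (the cutoff is specified in Step 5 below). The
outgoing and incoming states are
\begin{equation}
\cW_\pm\varphi=\lim_{t\to\pm\infty}\e^{\i tH}
J_0\bigl(\e^{-\i tH^\rel}\varphi\otimes\Omega\bigr)\ .
\label{wave}
\end{equation}

\begin{theorem}
\label{main}
Let $N_1,N_2\ge1$ and $0\ne b\in\R^9$. Let $\varphi,\varphi'$ be smooth momentum
space wave functions, supported in a closed ball $K$ which does not meet the
line $\R b$, and let $\varphi^\lambda=\e^{-\i\lambda b\cdot p}\varphi$. Then the limits
(\ref{wave}) exist for these vectors, and as $\lambda\to\infty$
\begin{align*}
(\cW_+\varphi'^\lambda,\cW_-\varphi^\lambda)=(\varphi',\varphi)
+\frac{\i N_1N_2}{\lambda^6}\int\frac{|v|^3}{|b_\perp|^6}\,
\bigl(\varphi'(p),\varphi(p)\bigr)_{\C^{256}}\,dp+o(\lambda^{-6})\ ,
\end{align*}
where $b_\perp$ is the component of $b$ orthogonal to $p$.
\end{theorem}

Since $\int(1+t^2)^{-7/2}dt=16/15$, the scattering phase in the theorem is
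$-\int V\,dt$ along the line $x=\lambda b+tv$. It depends neither on the
polarizations nor on the internal structure of the bound states, except through
the product $N_1N_2$. Taking $\varphi'=\varphi$ of norm one, we also see that the total
probability of excitation, break-up or exchange of constituents is
$o(\lambda^{-6})$. The ranks and the velocity range are fixed throughout; nothing is
claimed about $N\to\infty$ or about scattering through finite angles.

The coefficient in (\ref{newton}) is obtained quickly if the blocks are treated
as classical points. The off-diagonal entries are then oscillators with slowly
varying frequencies, and their zero point energies cancel up to the fourth
order in $v$. The actual blocks, however, are strongly coupled, and $\Omega$ is not
separated by a gap from their continuous spectrum. Eliminating $W$ produces
operators in $Y$, from up to three loops, with coefficients decaying no faster
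than $r^{-7}$, and any of them could mask (\ref{newton}). We shall work with the
effective supercharges instead of the effective Hamiltonian. A discrete symmetry
and a change of variables show that they act on $\Omega$ like the free ones, up to
$O(r^{-4})$. The effect of this error is of second order and turns out to be
$o(\lambda^{-6})$. The supersymmetry algebra then removes all expectation values in
$\Omega$ which could compete with (\ref{newton}).

The argument also requires that the two bound states overlap with probability
$o(\lambda^{-6})$. This is ensured by the following estimate, which we prove as well.

\begin{proposition}
\label{mom}
For every $N$ and every $s<27/4$ we have $\int|X|^s|\Omega_N|^2\,dX<\infty$.
\end{proposition}

The formal asymptotics of \cite{fghhy,ly} suggest that this holds for $s<9$. Any
$s>6$ would serve our purpose.

We close with the earlier work. The one-loop potential (\ref{newton}) is due to
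\cite{ba,dkps,bfss}. It was extended to spin dependent terms in \cite{psw}, and to
arbitrary classical blocks in \cite{kt}. That such computations leave out the
bound state wave functions is pointed out in \cite{bbpt}. For $N=2$ it was argued
in \cite{pss} that supersymmetry protects the terms of order $v^2$ and $v^4$.
Lemma \ref{flat} is an operator version of their statement on $v^2$, and Lemma
\ref{loop} rederives the known one-loop number. Recent studies of low energy
amplitudes involving $\Omega_2$, at the level of theoretical physics, are
\cite{sz,tail}. Existence and completeness of the wave operators are established
in \cite{qi}, which does not evaluate amplitudes; we do not use that result. We
know of no earlier proof of Theorem \ref{main}, even for $N_1=N_2=1$. As for the
methods, the coordinates and the cancellation at order $r^{-1}$ are those of
\cite{fghhy,hh}, and Step 1 is adiabatic perturbation theory in the manner of
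\cite{pst}. Limiting profiles of the kind used for Proposition \ref{mom} occur in
\cite{oa}, and the subharmonicity argument goes back to \cite{sw}.

\section{Proofs}

We write $A\lesssim B$ for $A\le CB$, with $C$ independent of the large parameters,
and $\gamma(\xi)=\gamma^i\xi_i$. Both proofs use the following coordinates.

\head{Coordinates near separated blocks.}
Fix a partition of $N$ into $k\ge2$ blocks. Let $\fh=\fz\oplus\fk$ be the block
diagonal subalgebra of $\fg$, split into its center and its semisimple part. Let
$G_\fh$ be the corresponding subgroup, and $\fm=\fh^\perp$. An element $x\in\fz^9$
assigns a position $x_a\in\R^9$ to each block, and is called regular if all
distances $r_{aa'}=|x_a-x_{a'}|$, $a\neq a'$, are positive. The conjugates of the
regular elements form a submanifold $\cM\subset\fg^9$. Its normal space at $x$
consists of the $Y+W$ with
\[
Y\in\fk^9\ ,\qquad W\in\fm^9\ ,\qquad (x_a-x_{a'})\cdot W_{aa'}=0\ .
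\]
Let $\Sigma$ be the set of these $X=x+Y+W$ with $|Y|+|W|<\epsilon_0|x|$, where the
direction of $x$ ranges over a compact set of regular elements (over all
directions if $k=2$). For small $\epsilon_0$ the tubular neighborhood theorem
identifies invariant wave functions near $\cM$ with $G_\fh$ invariant functions on
$\Sigma$, up to permutations of equal blocks. We absorb the square root of the
Jacobian in the wave function. The variables $x,Y,\theta_\fh$ are called slow, and
$W,\partial_W,\theta_\fm$ fast.

At $X\in\Sigma$ every vector of $\fg^9$ is uniquely the sum of a vector tangent to
$\Sigma$ and of one of the form $[\xi,X]$, $\xi\in\fm$. On invariant functions the
derivative along $[\xi,X]$ equals the action of $\xi$ on the fermions, which is a
sum of terms $\theta_\fh\theta_\fm$ and $\theta_\fm\theta_\fm$. So on $\Sigma$ we have,
with indices suppressed,
\begin{equation}
Q_\alpha=\theta\,a(X)\,\partial+\theta\,[X,X]+\theta\theta\theta\,c(X)+\theta\,c'(X)\ .
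\label{slice}
\end{equation}
The coefficients $a,c,c'$ are smooth and homogeneous of degrees $0,-1,-1$, and $c'$
comes from the Jacobian and from ordering. The same substitution expresses $H$ on
$\Sigma$. Averaging with the adjoints, which changes nothing on invariant functions,
we may take these expressions to be symmetric. They have four properties.

(a) At $W=0$ the space $\fh^9$ is tangent to $\Sigma$, and the vectors of $\fm^9$ are
split within $\fm^9$. Hence the coefficients of $\theta_\fh\partial_W$ and of
$\theta_\fm\partial_{\rm slow}$ vanish there. Moreover, apart from the Jacobian and
ordering terms, the part of $Q_\alpha$, resp.\ $H$, without fast variables is the
supercharge $Q^0_\alpha$, resp.\ the Hamiltonian $H^0$, of the gauge algebra $\fh$.

(b) By invariance under $\exp\fz$, no term of the Taylor expansion in $(Y,W)$ is
linear in the fast variables. For $k=2$ all terms are even in them, because
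$\exp(\pi T)$ acts as $-1$ on $\fm$.

(c) Consider the terms which are quadratic in the fast variables and contain no
slow variable except for the position $x$. Those of $H$ form an oscillator
$H^{\rm f}$. For each complex entry of the block $W_{aa'}$ it consists of $16$ real
oscillators of frequency $r_{aa'}$, and of $16$ complex fermions with one-particle
Hamiltonian $\gamma(x_a-x_{a'})$. The ground state energies $\pm8r_{aa'}$ cancel.
Thus $H^{\rm f}\ge0$ has a gap $\min r_{aa'}$ above a unique zero mode $\Phi(x)$. This
is $G_\fh$ invariant, since half of the fermion modes are filled. The corresponding
terms of $Q_\alpha$ form the operator
\[
F_\alpha=\langle(\gamma^i\theta_\fm)_\alpha,-\i\partial_{W_i}\rangle
+\langle(\gamma^{ij}\theta_\fm)_\alpha,[x_i,W_j]\rangle\ .
\]
It satisfies $\sum_\alpha F_\alpha^2=16H^{\rm f}$, so that $F_\alpha\Phi=0$.

(d) Let a bar denote entrywise conjugation, an automorphism of $\fg$. The
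antiunitary maps
\[
\Theta:(X,P,\theta)\mapsto(-\bar X,\bar P,\bar\theta)\ ,\qquad
\Theta':(X,P,\theta)\mapsto(-X,P,\theta)
\]
commute with the $Q_\alpha$ and respect the above construction. The map $\Theta$
fixes $x$, and it reverses $\theta_\fz$ and the momentum of $x$.

\head{Proof of Theorem \ref{main}.}
Now $k=2$, and we write $xT$ for the element of $\fz^9$, with $r=|x|$ and $e=x/r$.
The variables $Y$, $P_Y$, $\theta_\fk$ are called internal. We have
\[
Q^0_\alpha=Q^\rel_\alpha+Q^\inn_\alpha\ ,\qquad
Q^\rel_\alpha=\mu^{-1/2}(\gamma(p)\vt)_\alpha\ ,\qquad H^0=H^\rel+H^\inn\ ,
\]
and $\ker H^\inn=\C\Omega$. Fix $s=13/2$. The {\it bosonic weight} of a monomial $O$
in the internal variables is the number of factors $Y$ plus twice the number of
factors $P_Y$. If it equals $d$, then
\begin{equation}
\|(1+|Y|)^{s/2-d}\,O\Omega\|<\infty\ .
\label{ell}
\end{equation}
This follows from Proposition \ref{mom} and from interior elliptic estimates for
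$H^\inn\Omega=0$ on balls of radius $(1+|Y|)^{-2}$. In particular the {\it mean}
$(\Omega,O\Omega)$ is an absolutely convergent integral if $d\le6$.

\step{Step 1. The effective supercharges.}
Put $w=r^{1/2}W$. The states of the variables $w,\theta_\fm$ form a $Spin(9)$
homogeneous Hilbert bundle over the sphere $|e|=1$, and we define $p=-\i\nabla_x$ by
its canonical connection. Then $H^{\rm f}=r\cN$, where $\cN$ is parallel and has its
spectrum in $\mathbb N_0$. We choose $\Phi$ to be $Spin(9)$ invariant, hence parallel.

A {\it term} is a Weyl ordered product of three factors: a smooth homogeneous
function of $x$, a polynomial in $w,\partial_w,\theta_\fm$, and a monomial in
$p,Y,P_Y,\theta_\fh$. Its {\it order} is the degree of homogeneity. Its {\it weight}
is the order, plus $1$ for each $Y$, plus $2$ for each $p$ or $P_Y$, plus $3/2$ for
each $\theta_\fh$. We consider formal series with finitely many terms of each order,
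the orders being bounded above. Reordering slow variables does not raise the
order, and it lowers the weight by a positive multiple of $3$.

Taylor expansion turns $Q_\alpha$ and $H$ into such series. If $X,\partial,\theta$
are given the degrees $1,2,3/2$, then by (\ref{slice}) $Q_\alpha$ has degree $7/2$
and $H$ has degree $4$, apart from the Jacobian and ordering terms, whose degrees
are lower by multiples of $3$. The weight of a fast factor is $3/2$ less than its
degree. Hence (a) and (b) imply
\begin{equation}
Q_\alpha-Q_\alpha^0\ \text{ has weights in }\tfrac12-3\mathbb N_0\ ,\qquad
H-H^0\ \text{ has weights in }1-3\mathbb N_0\ .
\label{wt}
\end{equation}
In particular $H-r\cN$ has order $\le0$.

The map $[\cN,\cdot\,]$ is diagonalizable on polynomials in the fast variables.
Let $B$ be the part of highest order, say $-m\le0$, among the components of $H$
belonging to its non-zero eigenvalues. Let $A$ be the solution of $r[\cN,A]=-B$
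which is made of such components. It is antisymmetric, of order $-m-1$, with
weights in $-3\mathbb N_0$. Conjugation with $\e^A$ removes $B$ and adds only terms of
order $\le-m-1$. It preserves (\ref{wt}), because $Q^0_\alpha$ and $H^0$ contain only
slow variables, so that a commutator with them loses at least $3$ in weight. By
iteration we get a formal unitary $U$ such that $U^*HU$ commutes with $\cN$, and
$U-1$ has order $\le-1$ and weight $\le0$.

On invariant vectors $U^*Q_\alpha U$ commutes with $U^*HU$. The part of highest order
of its block from $\ker\cN$ to $(\ker\cN)^\perp$ is therefore annihilated by $r\cN$,
so this block vanishes. Compressing to $\ker\cN$ gives series
$q_\alpha=Q^0_\alpha+\kappa_\alpha$ and $h$ in the slow variables such that, order by order
on invariant $\Psi$,
\begin{gather}
Q_\alpha U(\Psi\Phi)=U((q_\alpha\Psi)\Phi)\ ,\qquad HU(\Psi\Phi)=U((h\Psi)\Phi)\ ,
\label{int}\\
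\{q_\alpha,q_\beta\}=2\delta_{\alpha\beta}h\ .
\label{alg}
\end{gather}
They obey (\ref{wt}), are symmetric, and are covariant under $G_\fh$, $Spin(9)$,
$\Theta$ and $\Theta'$. Every term of $\kappa_\alpha$ contains an odd number of fermions.
Hence a term of order $-m$ has $m\in\{1,2,\ldots\}$, and its internal factor has
bosonic weight $\le m-1$. Below we make some further conjugations, with
generators of weight $0$ and negative order. They preserve all these properties
and will be absorbed in $U$.

\step{Step 2. The terms of order $\ge-3$.}
For $m\le3$ the monomial in a term of $\kappa_\alpha$ of order $-m$ has weight
$m+1/2$. Up to spatial and spinor indices, the $G_\fh$ invariant monomials of these
weights are
\[
\vt\ ,\quad\langle\theta,Y\rangle\ ,\quad\vt\langle Y,Y\rangle\ ,\quad
\i\,\mathrm{tr}(\theta\{Y,Y\})\ ;\qquad
\vt p\ ,\quad\langle\theta,P_Y\rangle\ ,\quad\langle\theta,[Y,Y]\rangle\ ,
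\]
with the internal variables all taken from one block. Their coefficients are
real. The first four are odd under $\Theta$ and therefore absent. So $\kappa_\alpha$ has
order $\le-3$.

The coefficients of the other three are $16\times16$ matrices which are $Spin(9)$
covariant and, by $\Theta'$, even in $x$. Decompose
$\mathrm{End}\,\R^{16}=\bigoplus_{l\le4}\Lambda^l\R^9$ under the stabilizer $Spin(8)$ of
$e$. One finds that the even covariants with one vector index are $\gamma^i$ and
$e^i\gamma(e)$. Those with two antisymmetric indices are $\gamma^{ij}$ and the
antisymmetric part of $e^ie_l\gamma^{lj}$. At $e=e_9$ the contribution of one block is
thus $r^{-3}$ times
\begin{align*}
&c_1\langle(\gamma^i\theta)_\alpha,P_i\rangle+c_2\langle(\gamma^9\theta)_\alpha,P_9\rangle\\
&\qquad+\tfrac12c_3\langle(\gamma^{ij}\theta)_\alpha,[Y_i,Y_j]\rangle
+c_4\langle(\gamma^{9j}\theta)_\alpha,[Y_9,Y_j]\rangle\ .
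\end{align*}
The generators $r^{-3}\langle e\cdot Y,e\cdot P_Y\rangle$ and
$r^{-3}\langle Y_i,P_{Y_i}\rangle$ of that block rescale $Y_9$, resp.\ all $Y_i$.
Conjugating with suitable multiples of them we arrange $c_2=0$ and $c_1=c_3$. The
$c_1$ and $c_3$ terms then form a multiple of the supercharge of the block.

Now take the terms of order $-3$ in (\ref{alg}) and commute them with the function
$\langle Y_9,Y_2\rangle$ of that block. The symmetric part of $\gamma^i\gamma^{9j}$ is
$\delta^{i9}\gamma^j-\delta^{ij}\gamma^9$ for $j\le8$. We find that
$c_4\sum_j\gamma^j\langle Y_2,[Y_9,Y_j]\rangle$ is a multiple of the identity matrix, so
$c_4=0$. Hence the only internal terms of order $-3$ are $r^{-3}$ times multiples of
the supercharges of the two blocks, and these annihilate $\Omega$.

\step{Step 3. The mean of $\kappa_\alpha$.}
The terms of order $\ge-7$ have a finite mean. The state $\Omega$ is invariant under
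$Spin(9)$ and, by uniqueness, up to a phase under $\Theta$ and $\Theta'$. Invariance
under $-1\in Spin(9)$ shows that an odd number of internal fermions has mean zero.
So the mean consists of symmetric terms $\i^l\vt^{2l+1}p^nf(x)$ with real $f$.
Under $\Theta$ such a term is multiplied by $(-1)^{l+n+1}$, so $l+n$ is odd. By
(\ref{wt}) we have $3l+2n\le6$. This leaves $l+n=1$, and a term $\kappa^*_\alpha$ of
the form $\vt p^3$, which has order $-7$ and comes without internal factor.

Let $\kappa^{[m]}_\alpha$, for $3\le m\le7$, be the mean of the terms whose non-internal
factor is $\vt p$ with order $-m$, or $\vt^3$ with order $-m-1$. By (\ref{wt}) their
internal factors have weight $m-3$ or $m-6$. No invariant is linear in the
internal variables. Hence $\kappa^{[4]}_\alpha=0$, and $\kappa_\alpha^{[3]}$ involves no
internal factor. We determine the $\kappa^{[m]}_\alpha$ by the next lemma.

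\begin{lemma}
\label{flat}
Let $m\ge3$, and let $\sigma_\alpha=(E^i(x)\vt)_\alpha p_i+C_\alpha(x)$ be Weyl ordered
and $Spin(9)$ covariant. Assume that $E^i$ is even and homogeneous of degree $-m$,
that $C_\alpha$ is cubic in $\vt$ and homogeneous of degree $-m-1$, and that
\begin{equation}
\{Q^\rel_\alpha,\sigma_\beta\}+\{Q^\rel_\beta,\sigma_\alpha\}=2\delta_{\alpha\beta}\,g
\label{lin}
\end{equation}
for some $g$. Then $\sigma_\alpha=\i[Q^\rel_\alpha,\Gamma]$, where $\Gamma$ is a multiple of
$r^{-m}x\cdot p$.
\end{lemma}

\noindent{\it Proof.} We may set $\mu=1$. On Weyl symbols, in which $\vt$ is a
Grassmann variable, the graded commutator with $Q^\rel_\alpha$ is
\[
D_\alpha=(\gamma(p)\partial_\vt)_\alpha-\i(\gamma(\nabla)\vt)_\alpha\ ,\qquad
D_\alpha^2=-\i p\cdot\nabla\ .
\]
As in Step 2, $E^i=r^{-m}(c_1\gamma^i+c_2e^i\gamma(e))$. Since
\[
\i D_\alpha(r^{-m}x\cdot p)=r^{-m}\bigl(\gamma(p)\vt-m(e\cdot p)\gamma(e)\vt\bigr)_\alpha
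\]
solves (\ref{lin}), we may assume $c_2=0$, and must show $\sigma_\alpha=0$. By
(\ref{lin}), $g=D_\alpha\sigma_\alpha$ for each $\alpha$, whence
$D_\alpha g=-\i p\cdot\nabla\sigma_\alpha$. For $x$ not parallel to $p$ let
\[
I(x,p)=\int g(x+tp,p)\,dt=I_0+I_1+I_2\ ,
\]
where $I_l$ has degree $2l$ in $\vt$. Then $D_\alpha I=0$. Multiplying by
$(\gamma(p)\vt)_\alpha$ and summing over $\alpha$ gives
\begin{equation}
(2l+2)\,p^2I_{l+1}=\i\,(\vt\cdot\gamma(p)\gamma(\nabla)\vt)\,I_l\ ,\qquad I_3=0\ .
\label{rec}
\end{equation}

Take $p=e_9$, so that $I$ is a function of $x\in\R^8$. The part of $g$ without $\vt$
is $c_1r^{-m}p^2$, so $I_0$ is a positive multiple of $c_1|x|^{1-m}$. By (\ref{rec}),
$\Lambda(\nabla)I_0=0$, where $\Lambda(\xi)=(\vt\cdot\gamma^9\gamma(\xi)\vt)^3$. Now
\[
\Lambda(\nabla)|x|^{1-m}=|x|^{-m-5}\bigl(c'\Lambda(x)+c''x^2\Delta\Lambda(x)\bigr)
\]
with $c'\ne0$. If this vanished, $\Lambda$ would vanish on the complex cone $\xi^2=0$.
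But for $\xi\ne0$ on that cone the antisymmetric matrix $\gamma^9\gamma(\xi)$ has rank
$8$, so that $\Lambda(\xi)\ne0$. Hence $c_1=0$, and $I=0$ by (\ref{rec}).

We are left with $g=p_ia_i(x)+g_2(x)$, where $a_i$ is quadratic and $g_2$ is quartic
in $\vt$. The decomposition $\Lambda^2\R^{16}=\Lambda^2\R^9\oplus\Lambda^3\R^9$ and
covariance give $a_i=c\,r^{-m-2}x_j\,\vt\cdot\gamma^{ij}\vt$. Then $I_1=0$ forces $c=0$.
On each two-dimensional affine plane missing the origin, $g_2$ is integrable and
has vanishing line integrals. By injectivity of the Radon transform, $g_2=0$. Thus
$p\cdot\nabla C_\alpha=0$, and $C_\alpha=0$ because it decays. \hfill$\square$

\medskip
To verify (\ref{lin}) for $\kappa^{[m]}$, select in (\ref{alg}) the terms whose
non-internal factor is $p^2$, $p\vt^2$ or $\vt^4$, with the orders $-m$, $-m-1$,
$-m-2$ respectively. Their weight is $4-m$ plus that of the internal factor. By
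(\ref{wt}) the latter is at most $4$, so we may take the mean. The anticommutators
of $Q^\rel$ with $\kappa$ give the left side of (\ref{lin}). Those of $Q^\inn$ with
$\kappa$ have mean zero, since $Q^\inn_\alpha\Omega=0$; the integration by parts is
justified by (\ref{ell}).

There remains $\{\kappa_\alpha,\kappa_\beta\}$, whose weights lie in $-2-3\mathbb N_0$. It can
contribute only for $m=6$ with no internal factor, or for $m=7$ with an internal
factor of weight $1$. The second case does not occur. In the first case the
contribution is part of the Poisson bracket of the terms of weight $1/2$,
evaluated where the internal variables vanish. As no invariant is linear in those
variables, only terms without internal factor enter. These have $l+n$ odd, and a
bracket of the form $p^2$, $p\vt^2$ or $\vt^4$ requires $l+n=1$ for both. So the
contribution is quadratic in $\kappa^{[3]}$.

Hence Lemma \ref{flat} applies to $\kappa^{[3]}$. We remove $\kappa^{[3]}$ by a
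conjugation whose generator is a multiple of $r^{-3}x\cdot p$. This does not affect
the conclusion of Step 2. Afterwards the lemma applies for $m=5,6,7$ too. The
outcome is that the mean of the terms of $\kappa_\alpha$ of order $\ge-7$ equals
\begin{equation}
\i[Q^\rel_\alpha,\Gamma]+\kappa^*_\alpha\ ,\qquad
\Gamma=\sum_{m=5}^7c_m\,r^{-m}x\cdot p\ ,
\label{mean}
\end{equation}
up to a term of order $-8$. In particular the terms of order $-4$ have mean zero.

\step{Step 4. The quartic term.}
Let $h^*(x,p)$ be the part of $h$ which is quartic in $p$ and has order $-7$. Its
weight is $1$, so by (\ref{wt}) it contains no other variables. From $h=q_1^2$ we get
\begin{equation}
\{Q_1^\rel,\kappa_1^*\}=h^*+\text{terms of order }-8\ ,
\label{star}
\end{equation}
because $\kappa_1^2$ has weight $\le-2$, and the terms of weight $1$ in
$\{Q_1^\inn,\kappa_1\}$ all contain internal variables.

\begin{lemma}
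\label{loop}
For non-zero $b\perp v$ we have
$\int h^*(b+tv,\mu v)\,dt=-N_1N_2|v|^3|b|^{-6}$.
\end{lemma}

\noindent{\it Proof.} Write the second equation (\ref{int}) as
$[H^0,U]+(H-H^0)U=U(h-H^0)$ on $\ker\cN$, and keep the terms of weight $1$. For
these the slow variables commute, and $\i[H^0,\cdot\,]$ is the derivative along the
classical flow of $H^0$. That flow preserves $Y=P_Y=\theta_\fh=0$. We set these
variables to zero and evaluate along $x=b+tv$. The result is
\begin{equation}
(H_2(t)-\i\partial_t)\,u=h_1u\ .
\label{adi}
\end{equation}
Here $H_2$ is the part of $H$ quadratic in the fast variables, $u=\Phi+\ldots$ is a
normalized formal series of fast states whose term of degree $n$ in $v$ is
$O(r^{-2n})$, and $h_1$ is a scalar series whose term of degree $4$ is $h^*$. Because
$\cN$ has a gap, (\ref{adi}) determines $u$ recursively, up to a phase which is a
series of the same kind. A change of phase adds a time derivative to $h_1$ and
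leaves $\int h^*dt$ unchanged. We may therefore use any solution of (\ref{adi}), in
any frame for the fast variables.

Scalar terms of $H_2$ have degree $\le2$ in $v$ and do not affect $h^*$. So it suffices
to compute $H_2$ classically. Let $v'T$ and $\Pi$ be the components of $P$ in $\fz^9$
and $\fm^9$. Gauss' law $[X_i,P_i]=0$ gives $e\cdot\Pi=v'\cdot W/r$. The gauge condition
gives $e\cdot dW=-dx\cdot W/r$, so the form $\langle P,dX\rangle$ shows that
\[
p=\mu v'-\langle e\cdot\Pi,W\rangle/r\ ,
\]
if $W$ is referred to a parallel frame of $e^\perp$. To second order the kinetic
energy is thus
\[
\frac{p^2}{2\mu}+\frac12|\Pi_\perp|^2+\frac32\,\frac{|v\cdot W|^2}{r^2}\ .
\]
Consequently $H_2$ consists of $N_1N_2$ copies of the following system: $14$
oscillators of squared frequency $r^2$, two of squared frequency
$r^2+3|v|^2|b|^2r^{-4}$, and $8$ two-level systems, obtained by reducing
$\gamma(b+tv)$ to $2\times2$ blocks, each with its lower level filled. By homogeneity
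we may take $|b|=|v|=1$, so that $r^2=1+t^2$, while still counting degrees in $v$. A
prime will denote $d/d\xi$, where $d\xi=r\,dt$.

For an oscillator of squared frequency $r^2+f$ the Gaussian
\[
(\omega/\pi)^{1/4}\exp\bigl(-(\omega+\i\dot\omega/2\omega)W^2/2\bigr)
\]
solves (\ref{adi}) with $h_1=\omega/2$, provided that
$\omega^2=r^2+f+\omega^{1/2}\partial_t^2\omega^{-1/2}$. With $\omega=r\tilde\omega$ this reads
\[
\tilde\omega^2=1+G+\tilde\omega^{1/2}(\tilde\omega^{-1/2})''\ ,\qquad
G=fr^{-2}+r^{-3/2}\partial_t^2r^{-1/2}\ .
\]
The function $G$ has degree $2$ in $v$, so the term of degree $4$ in $\tilde\omega$ is
$-(G^2+G'')/8$. For $f=0$ and for $f=3r^{-4}$ we have, respectively,
\[
G=\tfrac34r^{-4}-\tfrac54r^{-6}\ ,\qquad G=\tfrac34r^{-4}+\tfrac74r^{-6}\ .
\]
The integrals of $r^{-7},r^{-9},r^{-11}$ over $t$ are $16/15$, $32/35$, $256/315$. Hence
the term of degree $4$ in $\int\omega\,dt$ is $-7/360$, resp.\ $-247/360$.

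In the frame rotating with $x$, and in the time $\xi$, a two-level system has the
Hamiltonian $\sigma_3+z\sigma_2$, with $z=r^{-3}/2$ and Pauli matrices $\sigma_i$. A second
rotation, by $\arctan z$, turns it into $\sqrt{1+z^2}\,\sigma_3\pm\frac12z'\sigma_1$ up to
off-diagonal terms of degree $4$. The term of degree $4$ in the lower level is
therefore $-(z'^2-z^4)/8$. Its integral over $\xi$ is
$-\frac18(\frac{72}{315}-\frac{16}{315})=-\frac1{45}$. The total is
\[
N_1N_2\Bigl(-7\cdot\frac7{360}-\frac{247}{360}-\frac8{45}\Bigr)=-N_1N_2\ ,
\]
as claimed. \hfill$\square$

\step{Step 5. Approximate solutions.}
From now on we omit the index $\alpha=1$. Put
$\varphi_t=\e^{-\i tH^\rel}\varphi^\lambda$, $\Psi_t=\varphi_t\otimes\Omega$ and $\ell=\lambda+|t|$.
The set $\lambda b+tK/\mu$ lies in a region $r\asymp\ell$ and, since $K$ is convex, it has
distance $\gtrsim\ell$ from its negative. By non-stationary phase, $\varphi_t$ and its
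derivatives are $O((\ell+r)^{-\infty})$ outside any neighborhood of this set of width
proportional to $\ell$. So a coefficient of order $-m$ contributes $O(\ell^{-m})$, and
coefficients may be cut off near $x=0$ without further mention.

Let $L=r^{19/20}$. Let $\chi(x,Y)$ be a smooth invariant cutoff, equal to $0$ unless
$r\ge r_0$ and $|Y|\le L$, and equal to $1$ if $r\ge2r_0$ and $|Y|\le L/2$, for some large
$r_0$. We take it to be a function of $|Y|/L$ for $r\ge 2r_0$. Let $\tilde U$ be $U$
truncated at a sufficiently low order. We define $J\Psi$ as the gauge invariant
extension of $\tilde U(\chi\Psi\Phi)$, smoothly cut off to $|W|\le1$. The last cutoff causes
errors $O(\e^{-cr})$. The bounded map $J_0$ is defined in the same way with $1$ in
place of $\tilde U$. If $N_1=N_2$, the extension is a sum over the two points of $\Sigma$
with positions $\pm x$. On our packets the overlap of the two summands is
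$O(\ell^{-\infty})$.

In a series of weight $\le c$, a term of order $-m$ has bosonic weight $\le m+c$. By
(\ref{ell}) it maps $\chi\Psi_t$ to a vector of norm $\lesssim\ell^{-m}(1+L^{m+c})$, where now
$L\asymp\ell^{19/20}$. The Taylor remainders of the coefficients in (\ref{slice}) obey
the same bound. Thus, if the truncation is low enough, (\ref{int}) and $U^*U=1$ hold
on the vectors considered below with errors $O(\ell^{-10})$. The same bound gives
$\|(J-J_0)\Psi_t\|\lesssim\ell^{-1/20}$. Define
\[
e_t[\varphi]=QJ\Psi_t-J(Q^\rel\varphi_t\otimes\Omega)\ .
\]
Up to $O(\ell^{-10})$, it is the extension of $\tilde U$ applied to
$([Q^0,\chi]+\kappa\chi)\Psi_t\,\Phi$, with $\kappa$ truncated. We claim that for some
$\delta>0$
\begin{align}
e_t[\varphi]&=\sum_nJ_0(f_n\varphi_t\otimes\zeta_n)+O(\ell^{-4-\delta})\ ,
\label{norm}\\
(J\Psi'_t,e_t[\varphi])&=\bigl(\varphi'_t,(\i[Q^\rel,\Gamma]+\kappa^*)\varphi_t\bigr)
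+O(\ell^{-7-\delta})\ .
\label{diag}
\end{align}
The sum in (\ref{norm}) is finite, the $f_n$ are terms of order $-4$ in $x,p,\vt$, and
the $\zeta_n$ are fixed invariant internal states orthogonal to $\Omega$.

To see this, note that
\[
L^{-1-s/2}\lesssim\ell^{-4-\delta}\ ,\qquad L^{-1-s}\lesssim\ell^{-7-\delta}\ .
\]
The commutator $[Q^0,\chi]$ is $O(1/L)$ and is supported in $|Y|\asymp L$, apart from the
negligible region $r\le2r_0$. By (\ref{ell}) it contributes $O(L^{-1-s/2})$ to the norm
and $O(L^{-1-s})$ to the matrix element. The terms of order $-3$ annihilate $\Omega$, so
they act only on $\chi$ and are smaller still. A term of order $-m$ has bosonic weight
$\le m-1$. It contributes $O(\ell^{-m}(1+L^{m-1-s/2}))$ to the norm, which is
$O(\ell^{-4-\delta})$ for $m\ge5$. For $m=4$ the internal factors map $\Omega$ into
$\mathrm L^2$, since $3<s/2$. Moving $\chi$ past them, and replacing $\tilde U$ by $1$, gains
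a power of $\ell$. The component along $\Omega$ vanishes by Step 3. This proves
(\ref{norm}). To the matrix element, a term with $m\ge8$ contributes
$O(\ell^{-m}(1+L^{m-1-s}))$. For $m\le7$, removing the cutoffs changes the contribution
by $O(\ell^{-m}L^{m-1-s})$. Both bounds are $O(\ell^{-7-\delta})$, and (\ref{mean}) gives
(\ref{diag}).

\step{Step 6. The scattering matrix.}
The class of admissible $\varphi$ is invariant under $Q^\rel$, and
\begin{equation}
(H-\i\partial_t)J\Psi_t=Qe_t[\varphi]+e_t[Q^\rel\varphi]\ .
\label{err}
\end{equation}
The vector
\[
u_t=(Q+\i)^{-1}J\bigl((Q^\rel+\i)\varphi_t\otimes\Omega\bigr)
=J\Psi_t-(Q+\i)^{-1}e_t[\varphi]
\]
therefore satisfies $\|(H-\i\partial_t)u_t\|\lesssim\ell^{-4}$ by (\ref{norm}). Integrating in $t$,
we see that the limits (\ref{wave}) exist, and that
\[
\Delta_t[\varphi]=\e^{-\i tH}\cW_+\varphi^\lambda-J\Psi_t
\qquad\text{obeys}\qquad
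\sup_t\|\Delta_t[\varphi]\|\lesssim\lambda^{-3}\ .
\]
The maps $\cW_\pm$ are isometric on our packets. Since $e_t\to0$ and $Q$ is closed,
they satisfy $Q\cW_\pm=\cW_\pm Q^\rel$.

The function $(\e^{-\i tH}\cW_+\varphi'^\lambda,J\Psi_t)$ tends to $(\varphi',\varphi)$ as
$t\to+\infty$, and to $(\cW_+\varphi'^\lambda,\cW_-\varphi^\lambda)$ as $t\to-\infty$.
Differentiating it and using (\ref{err}), we obtain
\begin{align}
(\cW_+\varphi'^\lambda,\cW_-\varphi^\lambda)-(\varphi',\varphi)
=&-\i\int\bigl(\e^{-\i tH}\cW_+Q^\rel\varphi'^\lambda,e_t[\varphi]\bigr)\,dt\nonumber\\
&-\i\int\bigl(\e^{-\i tH}\cW_+\varphi'^\lambda,e_t[Q^\rel\varphi]\bigr)\,dt\ .
\label{born}
\end{align}
We may replace the exact states on the right side by the approximate ones if
\begin{equation}
\int(\Delta_t[\varphi'],e_t[\varphi])\,dt=o(\lambda^{-6})
\label{second}
\end{equation}
for all admissible $\varphi,\varphi'$. By (\ref{norm}) it is enough to prove this with
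$J_0(f\varphi_t\otimes\zeta)$ in place of $e_t[\varphi]$, where $f$ has order $-4$ and
$\zeta\perp\Omega$. That integral is $O(\lambda^{-6}\|\zeta\|)$. The vectors
$\zeta=H^\inn\eta$, with $\eta\in C_0^\infty$ invariant, are dense in $\Omega^\perp$, because
the $\eta$ form a core and $\ker H^\inn=\C\Omega$. So it suffices to treat these.

Let $\Xi_t=J(f\varphi_t\otimes\eta)$. As $[H^\rel,f]$ has order $-5$ and $h-H^0$ has order
$\le-3$, we have
\[
(H-\i\partial_t)\Xi_t=J_0(f\varphi_t\otimes\zeta)+O(\ell^{-5})\ ,\qquad
\|\Xi_t\|+\|Q\Xi_t\|\lesssim\ell^{-4}\ .
\]
The error $O(\ell^{-5})$ contributes $O(\lambda^{-7})$. In the remaining integral we move
$H-\i\partial_t$ to $\Delta_t[\varphi']$. By (\ref{err}) the result is
\[
-\int\Bigl\{(e_t[\varphi'],Q\Xi_t)+(e_t[Q^\rel\varphi'],\Xi_t)\Bigr\}\,dt=O(\lambda^{-7})\ .
\]
This proves (\ref{second}).

By (\ref{diag}) and (\ref{star}), the right side of (\ref{born}) is now
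\[
-\i\int\bigl(\varphi'_t,(\i[H^\rel,\Gamma]+h^*)\varphi_t\bigr)\,dt+o(\lambda^{-6})\ .
\]
The commutator gives a time derivative, which integrates to zero. Finally,
conjugation with the free motion and the translation replaces $x$ by
$x+\lambda b+tv$. Taylor expansion in $x$ then gives
\[
(\varphi'_t,h^*\varphi_t)=\int h^*(\lambda b+tv,p)\,(\varphi'(p),\varphi(p))_{\C^{256}}\,dp
+O(\ell^{-8})\ .
\]
The theorem follows from Lemma \ref{loop}. \hfill$\square$

\head{Proof of Proposition \ref{mom}.}
We write $\Omega$ for $\Omega_N$, $\cE(f)=(f,Hf)$, and $m(R)$ for the integral of
$|\Omega|^2$ over $R\le|X|\le2R$. It suffices to show that $m(R)R^s$ is bounded for each
$0<s<27/4$. Suppose that it is not.

\step{Step 1. A limiting measure.}
Let $R_n$ maximize $m(R)\min(R,n)^s$. Then $R_n\to\infty$ and
\[
m(R)\le m(R_n)\max\bigl(1,(R_n/R)^s\bigr)\qquad\text{for all }R\ .
\]
From now on $R$ stands for $R_n$. Along a subsequence, the images of
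$|\Omega|^2dX/m(R)$ under $X\mapsto X/R$ converge to a gauge invariant measure $\nu\ne0$ on
$\fg^9\setminus\{0\}$ with
\begin{equation}
\nu(t<|X|<2t)\le\max(1,t^{-s})\ .
\label{growth}
\end{equation}
For a real invariant cutoff $\chi$ we have $\cE(\chi\Omega)=\frac12\||\nabla\chi|\Omega\|^2$.
The fermionic term of $H$ is $O(|X|)$, whereas the potential is quartic. Hence $\nu$ is
carried by the commuting matrices, that is, by the union of the manifolds $\cM$ of
all partitions.

Among the partitions with $\nu(\cM)>0$ choose one with the largest number $k$ of
blocks. Commuting matrices near a point of $\cM$ either lie in $\cM$ or belong to a
partition with more blocks. So near such a point $\nu$ is carried by $\cM$. We regard
$\nu|_\cM$ as a measure on the regular elements of $\fz^9\cong\R^D$, $D=9(k-1)$.

\step{Step 2. A Dirac equation.}
Fix a small ball $B$ of regular elements and a small $\epsilon>0$. Let
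\[
u=m(R)^{-1/2}\chi_1(x/R)\,\chi_2\bigl((|Y|^2+|W|^2)/(\epsilon R)^2\bigr)\,\Omega\ .
\]
Here $\chi_1=1$ on $B$ and is supported in a slightly larger ball, while $\chi_2=1$ near
$0$ and is supported in $[0,1]$. By the choice of $\cM$, the mass of $m(R)^{-1/2}\Omega$
in the region where $\chi_2$ varies tends to zero. Thus, for large $R$ and with
constants independent of $\epsilon$,
\begin{equation}
\|u\|\lesssim1\ ,\qquad\cE(u)\lesssim R^{-2}\ ,\qquad\|Q_1u\|_{x\in RB}=o(R^{-1})\ .
\label{apr}
\end{equation}

Let $f$ be invariant and supported within the same cutoffs. We bound its kinetic
energy from below by that in the directions $W$, and the potential by the
contribution of the $\fm$ components of the $[X_i,X_j]$. The latter is at least
$1-C\epsilon$ times the potential of $H^{\rm f}$. The fermionic terms of $H$ and $H^{\rm f}$
differ by $O(\epsilon R)$. With $\Pi$ now denoting the projection onto $\Phi$, this gives
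\begin{align}
\cE(f)&\ge cR\|(1-\Pi)f\|^2-C\epsilon R\|f\|^2\ ,\label{gap}\\
\|\nabla f\|^2+R^2\||W|f\|^2&\lesssim\cE(f)+R\|f\|^2\ .\label{grad}
\end{align}
In particular $\|(1-\Pi)u\|\lesssim\epsilon^{1/2}$, $\|\nabla u\|\lesssim R^{1/2}$ and
$\||W|u\|\lesssim R^{-1/2}$.

We need a better bound on one part of $u$. Let $\tau$ be the parity of the fermions
$\theta_\fm$, normalized by $\tau\Phi=\Phi$. It extends to a gauge covariant involution of
$\mathcal F$ near $\cM$, with $\nabla\tau=O(1/R)$. Put $u_\pm=\frac12(1\pm\tau)u$. Since
$\Pi u_-=0$, (\ref{gap}) and (\ref{grad}) give
\[
R\|u_-\|^2+\|\nabla u_-\|^2\lesssim\cE(u_-)\ .
\]
The part of the fermionic term of $H$ which is odd under $\tau$ is $O(|W|)$. Hence
\[
|(u_+,Hu_-)|\lesssim R^{-1}\bigl(\|\nabla u_+\|\|u_-\|+\|u_+\|\|\nabla u_-\|\bigr)
+\||W|u\|\|u_-\|\ ,
\]
which is $\lesssim R^{-1}\cE(u_-)^{1/2}$. Since $\cE(u_+)\ge0$, (\ref{apr}) now implies
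$\cE(u_-)\lesssim R^{-2}$, and so
\begin{equation}
\|u_-\|\lesssim R^{-3/2}\ ,\qquad\|\nabla u_-\|\lesssim R^{-1}\ .
\label{odd}
\end{equation}

Choose the phase of $\Phi(x)$ smoothly, homogeneous of degree $0$, and so that $\Phi$ is
real with respect to $\Theta$. Cutting $\Phi$ off inside $\Sigma$ causes only exponentially
small errors. Let $\psi$ be an invariant function of the slow variables, supported in
$x\in RB$, $|Y|\le2\epsilon R$. Write
\[
Q_1(\psi\Phi)-(Q_1^0\psi)\Phi=Z_-\psi+Z_+\psi\ ,
\]
where $Z_\pm\psi$ has $\tau$-parity $\pm1$. When acting on $\Phi$, the operators $W$,
$\partial_W$ and $\partial_x$ are $O(R^{-1/2})$, $O(R^{1/2})$ and $O(R^{-1})$. We go through
the terms of (\ref{slice}), using (a), (b) and (c).

The odd terms without a derivative on $\psi$ add up to $F_1\Phi+O(\epsilon R^{1/2})$, and
$F_1\Phi=0$. The others have the form $\theta_\fm\,O(|W|/R)\,\partial_{\rm slow}\psi$.
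Integrating by parts and using (\ref{odd}),
\[
|(Z_-\psi,u)|\lesssim\bigl(\epsilon R^{1/2}\|u_-\|+R^{-3/2}\|\nabla u_-\|\bigr)\|\psi\|
\lesssim\epsilon R^{-1}\|\psi\|\ .
\]

The even terms with a derivative on $\psi$ have the form
$\theta_\fh\,O(|W|^2/R^2)\,\partial_{\rm slow}\psi$. They contribute $O(R^{-5/2})\|\psi\|$ to
$(Z_+\psi,u)$. The other even terms come from $\theta_\fh\,O(|W|/R)\,\partial_W$,
$\theta_\fh[W,W]$, $\partial_x\Phi$, $c$ and $c'$. They are $O(1/R)$ and linear in $\theta_\fh$.
Their component orthogonal to $\Phi$ is paired with $(1-\Pi)u$, and contributes
$O(\epsilon^{1/2}R^{-1})\|\psi\|$. Their component along $\Phi$ is
$\theta_\fh\cdot\beta(x,Y)\,\psi$, with $\partial_Y\beta=O(R^{-2})$. If the derivative terms
are Weyl ordered, $\beta$ is real, because the compression of $Q_1$ to $\Phi$ is
symmetric. At $Y=0$, invariance under $G_\fh$ allows only $\theta_\fz$, and this is odd
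under $\Theta$. Hence $\beta(x,0)=0$ and $\beta=O(\epsilon/R)$.

Define the slow function $\tilde u$ by $\Pi u=\tilde u\Phi$. We have
\[
(Q_1^0\psi,\tilde u)=(\psi\Phi,Q_1u)-(Z_-\psi+Z_+\psi,u)\ ,
\]
so the above bounds and (\ref{apr}) give
$\|Q^0_1\tilde u\|_{x\in RB}\lesssim(\epsilon^{1/2}+o(1))R^{-1}$. We now let $\epsilon$ tend to
zero slowly along the sequence. Pass to the variable $y=x/R$, preserving norms, and
regard $\tilde u$ as a function of $y$ with values in the Hilbert space of the other
slow variables. Then $|\tilde u(y)|^2dy\to\nu$ on $B$, and
\begin{equation}
j:=\Bigl(-\i\sum_{l=1}^D\Gamma_l\partial_l+M\Bigr)\tilde u\longrightarrow0
\qquad\text{in }\mathrm L^2(B)\ .
\label{dirac}
\end{equation}
Here $\{\Gamma_l,\Gamma_{l'}\}=2\delta_{ll'}$, and $M$ is $\sqrt2R$ times the supercharge of
$\fk$. It is symmetric, independent of $y$, and anticommutes with the $\Gamma_l$.

\step{Step 3. Subharmonicity.}
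Let $\phi\in C_0^\infty(B)$ be real. Squaring the operator in (\ref{dirac}) on
$\phi\tilde u$ gives
\[
\int\phi^2\bigl(|\nabla\tilde u|^2+|M\tilde u|^2\bigr)+\int\phi\nabla\phi\cdot\nabla|\tilde u|^2=o(1)\ .
\]
At a given point choose the first axis along $\nabla|\tilde u|$. By (\ref{dirac}),
\[
|\partial_1\tilde u|\le\sum_{l\ge2}|\partial_l\tilde u|+|M\tilde u|+|j|\ .
\]
Apart from $|j|$ there are $D$ summands on the right. So for every $\eta>0$
\[
|\nabla\tilde u|^2+|M\tilde u|^2\ge(1+D^{-1}-\eta)\,\bigl|\nabla|\tilde u|\bigr|^2-C_\eta|j|^2\ .
\]
It follows that $|\tilde u|$ is bounded in $\mathrm H^1_{\rm loc}(B)$. A subsequence converges
weakly there, and strongly in $\mathrm L^2_{\rm loc}$, to a function $\rho$. Thus
$\nu=\rho^2dy$ and, by lower semicontinuity,
\[
\Delta\rho^2\ge2(1+D^{-1})|\nabla\rho|^2
\]
as distributions on the set of regular elements. In particular $\rho^2$ is
subharmonic and locally bounded there. The chain rule now shows that
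$(\rho^2+\eta)^{a/2}$ is subharmonic for $a=1-D^{-1}$, and so is its limit $\rho^a$.

By (\ref{growth}), $\rho^a$ is locally square integrable on $\R^D\setminus\{0\}$. The
non-regular elements form finitely many subspaces of codimension $9$. A cutoff at
distance $t$ from them has first and second derivatives which are $O(t^{5/2})$ in
$\mathrm L^2_{\rm loc}$. Hence $\rho^a$ is subharmonic on all of $\R^D\setminus\{0\}$. Its mean
over the sphere of radius $t$ is a convex function of $t^{2-D}$. This function is not
identically zero, and by (\ref{growth}) it tends to zero as $t\to\infty$. It is
therefore $\gtrsim t^{2-D}$ for small $t$. By Jensen's inequality,
\[
\nu(t<|X|<2t)\gtrsim t^{D-2(D-2)/a}=t^{-D(D-3)/(D-1)}\qquad(t\to0)\ .
\]
For $D\ge9$ we have $D(D-3)/(D-1)\ge27/4>s$, which contradicts (\ref{growth}).
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{ba} C. Bachas, D-brane dynamics, Phys. Lett. B {\bf 374} (1996) 37.

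\bibitem{bfss} T. Banks, W. Fischler, S.H. Shenker, L. Susskind, M theory as a
matrix model: a conjecture, Phys. Rev. D {\bf 55} (1997) 5112.

\bibitem{bbpt} K. Becker, M. Becker, J. Polchinski, A. Tseytlin, Higher order
graviton scattering in M(atrix) theory, hep-th/9706072.

\bibitem{ch} P.R. Chernoff, Essential self-adjointness of powers of generators of
hyperbolic equations, J. Funct. Anal. {\bf 12} (1973) 401.

\bibitem{dhn} B. de Wit, J. Hoppe, H. Nicolai, On the quantum mechanics of
supermembranes, Nucl. Phys. B {\bf 305} (1988) 545.

\bibitem{dln} B. de Wit, M. L\"uscher, H. Nicolai, The supermembrane is unstable,
Nucl. Phys. B {\bf 320} (1989) 135.

\bibitem{dkps} M.R. Douglas, D. Kabat, P. Pouliot, S.H. Shenker, D-branes and short
distances in string theory, Nucl. Phys. B {\bf 485} (1997) 85.

\bibitem{fghhy} J. Fr\"ohlich, G.M. Graf, D. Hasler, J. Hoppe, S.-T. Yau, Asymptotic
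form of zero energy wave functions in supersymmetric matrix models, Nucl. Phys. B
{\bf 567} (2000) 231.

\bibitem{ghh} G.M. Graf, D. Hasler, J. Hoppe, No zero energy states for the
supersymmetric $x^2y^2$ potential, Lett. Math. Phys. {\bf 60} (2002) 191.

\bibitem{hh} D. Hasler, J. Hoppe, Asymptotic factorisation of the ground-state for
SU(N)-invariant supersymmetric matrix-models, hep-th/0206043.

\bibitem{kt} D. Kabat, W. Taylor, Linearized supergravity from Matrix theory, Phys.
Lett. B {\bf 426} (1998) 297.

\bibitem{ly} Y.-H. Lin, X. Yin, On the ground state wave function of Matrix theory,
JHEP {\bf 11} (2015) 027.

\bibitem{oa} OpenAI, The unique threshold bound state of the SU(N) BFSS model,
preprint, 24 September 2026, github.com/openai/math.

\bibitem{pss} S. Paban, S. Sethi, M. Stern, Constraints from extended supersymmetry
in quantum mechanics, hep-th/9805018.

\bibitem{pst} G. Panati, H. Spohn, S. Teufel, Space-adiabatic perturbation theory,
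Adv. Theor. Math. Phys. {\bf 7} (2003) 145.

\bibitem{psw} J. Plefka, M. Serone, A. Waldron, The Matrix theory S-matrix, Phys.
Rev. Lett. {\bf 81} (1998) 2866.

\bibitem{qi} M. Qi, The matrix in pieces: complete BFSS scattering at finite rank,
arXiv:2611.31649.

\bibitem{sz} S. Sanjurjo, T. Zikopoulos, Bound states of two D0-branes and the
three-graviton coupling, arXiv:2611.17325.

\bibitem{sw} E.M. Stein, G. Weiss, On the theory of harmonic functions of several
variables I, Acta Math. {\bf 103} (1960) 25.

\bibitem{tail} The tail wags the graviton: breakup, exchange, and Einstein
amplitudes in Matrix theory, arXiv:2612.15944.

\end{thebibliography}

\end{document}
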